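\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}

\title{Symplectic 6-manifolds with free circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed oriented 5-manifold with infinite cyclic fundamental group. Suppose that its cup product form splits off a fixed, universal number of hyperbolic planes, and that $M$ is spin or this form is odd. We show that $S^1\times M$ is symplectic if and only if it is almost complex. In particular, $T^2\times Z$ is symplectic for every closed simply connected 4-manifold $Z$ for which $b_2^+$ and $b_2^-$ exceed a universal constant.
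\end{abstract}

\section{Introduction}

Friedl and Vidussi \cite{FV1} proved the conjecture of Taubes that, for a closed 3-manifold $M$, the product $S^1\times M$ is symplectic only if $M$ fibers over the circle. They later treated all circle bundles \cite{FV2}, and Bowden \cite{Bow}, building on work of Chen \cite{Chen}, treated all fixed point free actions. Together with a theorem of Baldridge \cite{Bal}, this shows that a symplectic 4-manifold with a non-trivial circle action also has a symplectic one.

Hajduk, Pawa{\l}owski and Tralle \cite{HPT} ask for necessary and sufficient conditions for $S^1\times M$ to be symplectic in higher dimensions. The only examples known to them are those in which $M$ is the mapping torus of a symplectomorphism. Their question is a test case for the general existence problem, in which no obstruction is known beyond an almost complex structure and a degree two class with non-zero top power (cf.\ \cite{Gh}). In this paper we answer it for 5-manifolds with fundamental group $\Z$ in a stable range. The answer is the opposite of the one in dimension four: fibering plays no role at all.

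We need a little notation. Let $M$ be a closed oriented 5-manifold with $\pi_1(M)=\langle t\rangle\cong\Z$, and let $\phi\in H^1(M,\Z)$ be dual to $t$. The \emph{cup product form} of $M$ is the symmetric form
\[\lambda_M(x,y)=\langle x\cup y\cup\phi,[M]\rangle\]
on $H^2(M,\Z)$. We write $\sigma(M)$ for the signature of a hypersurface dual to $\phi$, and $H$ for the hyperbolic plane.

\begin{thm}\label{main}
There is an integer $k_0$ with the following property. Let $M$ be a closed oriented 5-manifold with $\pi_1(M)\cong\Z$ such that $\lambda_M$ contains an orthogonal sum of $k_0$ copies of $H$. Assume that $M$ is spin or that $\lambda_M$ is odd. Then the following are equivalent:
\begin{enumerate}
\item $S^1\times M$ admits a symplectic form,
\item $S^1\times M$ admits an almost complex structure,
\item the integral Stiefel-Whitney class $W_3(M)$ vanishes.
\end{enumerate}
\end{thm}

The constant $k_0$ does not depend on $M$. Thus any closed oriented 5-manifold with fundamental group $\Z$ satisfies the hypotheses after it has been summed along a generating circle with one fixed manifold, namely $S^1\times(\mathbb{CP}^2\#k_0(S^2\times S^2))$. This operation only adds a finitely generated trivial summand to the $\Z[t^{\pm1}]$-module $\pi_2$. Hence the theorem allows Alexander modules that are not monic, or not even torsion, whereas $\pi_2(M)$ is a finitely generated abelian group whenever $M$ fibers.

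The theorem has content even for trivial fibrations.

\begin{cor}\label{torus}
If $Z$ is a closed simply connected smooth 4-manifold with $b_2^+(Z)>k_0$ and $b_2^-(Z)>k_0$, then $T^2\times Z$ is symplectic.
\end{cor}

When $Z$ is homeomorphic to a symplectic manifold this follows from the $s$-cobordism theorem (cf.\ \cite{HPT}). Corollary \ref{torus} also covers manifolds with $b_2^\pm$ even, which are not almost complex, and manifolds that violate the Bogomolov-Miyaoka-Yau inequality by an arbitrary amount. We also see that the results of Baldridge and Bowden have no analogue in dimension six.

\begin{cor}\label{noaction}
Let $M$ be a spin manifold as in Theorem \ref{main} such that $\sigma(M)\neq0$ and $\pi_2(M)$ is not a finitely generated abelian group. Then $S^1\times M$ is symplectic, but no non-trivial circle action on it preserves any symplectic form.
\end{cor}

An example is $M=(S^1\times Z)\#(S^2\times S^3)$ with $Z=K3\#k_0(S^2\times S^2)$.

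Our symplectic manifolds are Gompf sums \cite{Go} along a 4-torus of two manifolds of the form $S^1\times(\text{symplectic mapping torus})$. The gluing map does not match the two circle actions, and it kills a loop $s$ of one of the mapping tori. The Alexander matrix of that mapping torus is monic, but it can be made to agree with an arbitrary matrix modulo $(s-1)^2$. We show that the smooth type of the sum does not see the difference. Sums along 4-tori were used for other purposes by Akhmedov \cite{Akh}. Our reduction to surgery in the middle dimension follows Kreck \cite{Kr1}, as does the work of Bowden, Crowley and Stipsicz on Stein fillings \cite{BCS}. The uniformity of $k_0$ rests on the Lefschetz fibrations of positive signature of Baykur and Hamada \cite{BH} and on Ebeling's theory of vanishing lattices \cite{Eb}.

\section{Links of 2-spheres}

Let $Y$ be a compact connected oriented 5-manifold whose fundamental group $\pi$ is torsion free. A \emph{link} in $Y$ is a finite ordered collection of disjoint oriented 2-spheres in its interior, each with trivial normal bundle and a chosen lift to the universal cover. As $\pi_2(SO(3))=0$, there is only one way to do surgery on a link $\cL$, and we denote the result by $Y(\cL)$. It has fundamental group $\pi$. It contains a dual link $\cL^*$ with the same exterior as $\cL$, and with meridians and longitudes interchanged. The homology of link exteriors is taken with coefficients in $\Z\pi$.

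We put $\bar g=g^{-1}$ for $g\in\pi$ and write $A^*$ for the conjugate transpose of a matrix over $\Z\pi$. Every skew-hermitian matrix has the form $\Xi-\Xi^*$. The track of a generic homotopy of links is an immersion of cylinders $S^2\times I$ in $Y\times I$. Its equivariant intersection numbers form a skew-hermitian matrix $A$, and every such matrix occurs (cf.\ \cite{W3}, Theorem 5.8). If $A=0$, then Wall's self-intersection numbers vanish after adding local kinks. The Whitney trick then gives a concordance, and hence an isotopy \cite{Hud}.

Thus the end of a homotopy is determined up to isotopy by the initial link $\cL$ and the matrix $A$, and we denote it by $\cL+A$. This operation is additive, and it is natural under embeddings of codimension zero.

Let $\cO$ denote a trivial link in a ball and let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We use the following standard facts, in which $\pi$ is free abelian.

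\begin{itemize}
\item[(L1)] A handle slide with elementary matrix $\Phi$ that turns $\cL$ into $\cL'$ turns $\cL+A$ into $\cL'+\Phi^*A\Phi$, and it does not change the result of surgery. Sliding over a component of $\cO$ does not change the isotopy class of a split union $\cS\sqcup\cO$.

\item[(L2)] Let $\cS\cup\mathcal N$ be a link such that $\mathcal N$ is null-homotopic and $\cS$ has zero intersection with $H_3(Y,\Z\pi)$. Then the meridians $m_a$ of the link are linearly independent in its exterior. The link has the form $(\cS\sqcup\cO)+A$, where the diagonal block of $A$ belonging to $\cS$ is zero. The longitudes of $\mathcal N$ are $l_b=\sum_aA_{ab}m_a$, which fixes our sign convention.

\item[(L3)] If $1\neq v\in\pi$ and $A$ is an invertible skew-hermitian matrix over $\Z[v^{\pm1}]$, then $Y(\cO+A)\cong Y$ relative to the boundary.
\end{itemize}

For $A=J$, (L3) says that surgery on the Hopf link in $S^5$ gives $S^5$. The general case follows from this and (L1). Indeed, $L_6(\Z[v^{\pm1}])$ is generated by the Arf form \cite{Sh}, whose underlying matrix is $J$, so that $A$ is stably congruent to a sum of copies of $J$. Moreover, the Whitehead group of $\Z$ is trivial.

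The following lemma will produce our circle actions.

\begin{lem}\label{invisible}
Let $N$ and $Y$ be compact oriented 5-manifolds with $\pi_1(N)=\langle t\rangle\cong\Z$ and $\pi_1(Y)=\langle t,s\rangle\cong\Z^2$. Let $U$ be a connected codimension zero submanifold of both, with $\pi_1(U)=\langle t\rangle$. Let
\[j\colon S^1\times Y\longrightarrow S^1\times N\]
be an embedding that is the identity on $S^1\times U$ and satisfies $j_*(s)=1$. Let $\cL$ be a link in $U$, and let $A$ be a skew-hermitian matrix whose entries are divisible by $(s-1)^2$. Then replacing the image of $j$ by $S^1\times Y(\cL+A)$ gives a manifold diffeomorphic to $S^1\times N(\cL)$.
\end{lem}

\begin{proof}
Let $\Gamma_0\subset U$ be a regular neighbourhood of the union of $\cL$ with arcs that join its components to a base point and determine the lifts. Both $\Gamma_0$ and its boundary are simply connected, and removing $\Gamma_0$ from $Y$ or $N$ does not change the fundamental group. Let $N'$ be the closure of $N\setminus\Gamma_0$.

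Since $(s-1)^2$ is a unit multiple of the self-conjugate element $s-2+s^{-1}$, we can write $A=\Xi-\Xi^*$, where $\Xi$ is a sum of matrices with a single non-zero entry $\pm t^as^b(1-s)^2$. For each summand attach to $\Gamma_0$, inside $Y$, four 1-handles $\alpha_1,\dots,\alpha_4$ representing
\[t^as^b,\qquad t^as^{b+1},\qquad t^as^{b+1},\qquad t^as^{b+2}.\]
The resulting manifold $\Gamma$ has free fundamental group. Replacing the entry above by $\pm(\alpha_1-\alpha_2-\alpha_3+\alpha_4)$ lifts $A$ to a skew-hermitian matrix $\hat A$ over $\Z[\pi_1\Gamma]$. The link $\hat\cL=\cL+\hat A$ in $\Gamma$ is isotopic in $Y$ to $\cL+A$.

Let $\cG$ be the space of embeddings $\Gamma\to N$ that are the identity near $\Gamma_0$. The core of a handle sweeps out an element of $\pi_2(N')$ under a loop in $\cG$. By general position, and because $\pi_2(SO(4))=0$, this identifies the fundamental group of each component of $\cG$ with a product of copies of $\ker(w_2\colon\pi_2(N')\to\Z_2)$, one for each handle.

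Composing $j$ with the projection to $N$ gives a map from $Y\setminus\Gamma_0$ to the free loop space of $N'$, whose fundamental group is $\pi_2(N')\rtimes\langle t\rangle$. It sends $t$ to $(0,t)$ and $s$ to some $(\xi,1)$. As $s$ and $t$ commute, $t\xi=\xi$, and so $t^as^b$ is sent to $(b\xi,t^a)$. Moreover $w_2(\xi)=0$, because $w_2(S^1\times Y)$ vanishes on the torus $S^1\times s$. Hence there is a loop $g_\theta$ in $\cG$ whose classes on each quadruple of handles are
\begin{multline}\label{quad}
\big(b\xi,(b+1)\xi,(b+1)\xi,(b+2)\xi\big)\\
=b\,(\xi,\xi,0,0)+(b+1)(0,0,\xi,\xi)+(0,\xi,0,\xi),
\end{multline}
and such that $j$ and $(\theta,x)\mapsto(\theta,g_\theta(x))$ are homotopic, relative to the boundary, on the annuli $S^1\times(\text{core})$ in $S^1\times N'$. Homotopic surfaces in a 6-manifold are isotopic. Two framings of an annulus that agree on its boundary are compared by restricting them to one spanning arc, again since $\pi_2(SO(4))=0$. So after twisting the handles of $g_\theta$ if necessary, the two embeddings of $S^1\times\Gamma$ are isotopic.

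We claim that $g_\theta$ restricts to a null-homotopic loop of embeddings of a tubular neighbourhood of $\hat\cL$. It suffices to prove this for each of the three generators on the right of \eqref{quad}. Each of them moves two handles $\alpha,\alpha'$ by the same class $\xi$. These handles are homotopic in $N$ and occur with opposite signs in $\hat A$. After an isotopy they run side by side through a single thicker handle $\beta$. That is, $g_0$ factors through a manifold $\Gamma'$ in which $\alpha$ and $\alpha'$ are replaced by $\beta$, and the generator is represented by a loop of embeddings of $\Gamma'$ that moves only $\beta$. The image of $\hat A$ over $\Z[\pi_1\Gamma']$ does not involve $\beta$. Thus $\hat\cL$ can be isotoped off $\beta$ inside $\Gamma'$, which proves the claim.

It follows that the restriction of $j$ to a neighbourhood of $S^1\times\hat\cL$ is isotopic to $\mathrm{id}\times g_0$. So the manifold in question is $S^1\times N(g_0(\hat\cL))$. Finally $g_0(\hat\cL)$ is isotopic to $\cL$, since $A$ vanishes at $s=1$.
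\end{proof}

\section{Lagrangian spheres}

A \emph{root} is a vector of square $-2$. We now construct symplectic 4-manifolds of large rank and nearly arbitrary signature in which all but a bounded part of the homology is carried by Lagrangian spheres.

\begin{lem}\label{Q}
There is a constant $\kappa_0$ such that for all integers $\sigma$ and $n$ there is a closed spin symplectic 4-manifold $Q$ with $\sigma\le\sigma(Q)\le\sigma+\kappa_0$ and $b_2(Q)\ge n$ that has the following properties. It contains a symplectic torus $T$ with trivial normal bundle and exterior $Q^0$. There are compact simply connected codimension zero submanifolds $V_1\sqcup V_2\subset V\subset Q^0$, with $\partial V$ connected, a subgroup $L_V\subset H_2(V_1)$ and a hyperbolic plane $H'\subset H_2(V_2)$ such that:
\begin{enumerate}
\item $\pi_1(Q^0\setminus V)\cong\pi_1(Q^0)\cong\pi_1(Q)=\langle v\rangle\cong\Z$, and $\pi_1(T)$ maps onto this group,
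\item $H_2(Q^0)/L_V$ is generated by $\kappa_0$ elements,
\item for each unimodular sublattice $L\subset L_V$, every root of $L\oplus H'$ is represented by a Lagrangian sphere in $V$, and every root of $L\oplus vH'\subset\pi_2(Q^0)$ is represented by a Lagrangian sphere in $Q^0$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with three building blocks that do not depend on $\sigma$ or $n$. By \cite{BH} there is a spin Lefschetz fibration over $S^2$ of signature $16$. Its fiber $\Sigma$ has genus at least $3$, as in lower genus the signature is never positive. The spin structure gives a quadratic form $q$ on $H_1(\Sigma,\Z_2)$ that is $1$ on all vanishing cycles \cite{St}.

Call a simple closed curve \emph{admissible} if $q$ is $1$ on it. Call a positive factorisation $w$ of the identity admissible if all its curves are. The stabiliser of $q$ in the mapping class group is transitive on admissible curves. If $w$ is admissible, then the fibration defined by $w^2$ has a spin structure inducing $q$. Indeed, $q$ extends over the fibration over a disc defined by $w$, and the spin structures on two copies of this piece match along their boundaries.

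There is also an admissible factorisation of negative signature. To see this, choose a chain of five admissible curves. Its neighbourhood is bounded by two admissible curves $d_1,d_2$. If some curve occurs $k$ times in $w$, then after Hurwitz moves a product of two conjugates of $w$ contains the $k$-th power of the multitwist along $d_1\cup d_2$. Substituting the chain relation $k$ times gives an admissible factorisation in which a curve occurs $6k$ times. Its signature is $2\sigma(w)-16k$ by \cite{EN}, and iterating this step makes the signature negative. Taking squares, we obtain spin fibrations $X_+$ and $X_-$ of positive and negative signature that both induce $q$.

Next choose a finite set $\cC$ of admissible curves that contains the vanishing cycles of $X_\pm$ and normally generates $\pi_1(\Sigma)$. For the latter, take a standard system $a_i,b_i$ with $a_1,b_1$ admissible, and replace each inadmissible member by its band sum with $a_1$. We may also assume that $\cC$ is \emph{connected}, meaning that any two of its curves are joined by a sequence in $\cC$ whose consecutive algebraic intersection numbers are $\pm1$. Indeed, there is such a sequence of non-separating curves. An inadmissible term can be corrected by adding a class with $q=1$ that is orthogonal to it and to its two neighbours, and such a class exists since the genus is at least $3$.

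Let $X_0$ be defined by the square of an admissible factorisation in which every curve of $\cC$ occurs. We \emph{mark} all critical points of $X_\pm$, and in $X_0$ we mark one critical point for each curve of $\cC$. Fix $c_1,c_2\in\cC$ with $c_1\cdot c_2=1$. Give each block a symplectic form with symplectic fibers of area one, which is K\"ahler near the critical points and a product near one regular fiber (\cite{GS}, Theorem 10.2.18 and its proof). Every marked point then has a Lagrangian thimble, which near this fiber is the product of a curve and a ray. We take $c_1$ to be the boundary of the corresponding thimble in $X_0$.

Now choose discs $\Delta_1\sqcup\Delta_2\subset\Delta\subset\Delta^+\subset T^2$, and curves $v,y$ outside $\Delta^+$ that meet once. Let $Q'$ be the symplectic fiber sum of $T^2\times\Sigma$ with
\begin{itemize}
\item seven copies of $X_0$ and $n_\pm\ge7$ copies of $X_\pm$ over $\Delta_1$,
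\item seven copies of $X_0$ over $\Delta_2$,
\item one copy of $X_0$ over $\Delta^+\setminus\Delta$.
\end{itemize}
Then $Q'$ is spin. The preimages $V_1,V_2,V$ of $\Delta_1,\Delta_2,\Delta$ are simply connected.

Let $\Sigma'\subset\Sigma$ be a one-holed torus disjoint from $c_1$. It contains disjoint parallel curves $c,c'$ and a curve $c''$ meeting each of them once. The tori $T=v\times c$ and $T'=y\times c'$ are disjoint and Lagrangian. We make them symplectic by adding a small multiple of $\alpha\wedge\gamma$ to the symplectic form. Here $\alpha$ is a closed 1-form on $T^2$ that vanishes on $\Delta^+$ and is positive along $v$ and $y$, and $\gamma$ is a closed 1-form supported in $\Sigma'$ that is positive along $c$ and $c'$. Let $Q$ be the symplectic sum of $Q'$ and a $K3$ surface along $T'$ and an elliptic fiber, with the framing chosen so that $Q$ is spin (\cite{Go}, Proposition 1.2). A suitable choice of $n_\pm$ gives the required signature and rank.

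The last copy of $X_0$ kills $\pi_1(\Sigma)$, so $\pi_1(Q'\setminus V)$ is free on $v$ and $y$. The product of a parallel copy of $y$ with $c''$ meets $T$ once and misses $T'$. Hence the meridian of $T$ is a commutator involving $c''$, and is trivial. The sum with the $K3$ surface kills $y$, and (1) follows.

Join the copies over each $\Delta_\nu$ to a base point on $\partial\Delta_\nu$ by disjoint arcs. For $\nu=1$ we arrange that the first 21 arcs end at copies of $X_0,X_+,X_-,X_0,\dots$ in turn. Let $\delta_{i,k}$ be the thimble of the marked point $i$ in the $k$-th copy of its block, extended along the arc to the base point. Two such thimbles with the same $i$ fit together, over a smoothing of the two arcs, to form a Lagrangian sphere in the class $\delta_{i,k}-\delta_{i,l}$. Let $L_V$ be spanned by the spheres over $\Delta_1$.

Modulo the fiber class, $H_2(V_1)$ is a subgroup of the free abelian group on the critical points. The quotient of this free group by $L_V$ has rank independent of $n_\pm$. Since $H_2(Q^0,V_1)$ is also independent of $n_\pm$, we obtain (2).

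For fixed $i$ the spheres over $\Delta_1$ form a root system of type $A$. Suppose that the vanishing cycles of $i$ and $i'$ have intersection number $\pm1$. By our ordering of the arcs, two of the corresponding spheres lie over paths that cross once and have their ends in four different copies, so these spheres have intersection number $\pm1$. As $\cC$ is connected, all the spheres over $\Delta_1$ lie in one orbit of the group generated by their reflections. Over $\Delta_2$ we use only the twelve spheres $\delta_{i,k}-\delta_{i,k+1}$ belonging to $c_1$ and $c_2$. They form the standard distinguished basis of the Milnor lattice $(-E_8)\oplus2H$ of $x^2+y^3+z^7$, and we let $H'$ be a hyperbolic plane in this lattice.

Finally, join the two base points by an arc in $\Delta$ that avoids the interiors of $\Delta_1$ and $\Delta_2$. Over it we form one more Lagrangian sphere from two thimbles with boundary $c_1$. It has intersection number $\pm1$ with a sphere over $\Delta_1$ and with one over $\Delta_2$.

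We now apply Ebeling's theorem on complete vanishing lattices (\cite{Eb}, Section 5.3; see also \cite{Bea}). It says the following. Suppose that an even lattice is generated by a set of roots which is a single orbit of its own reflection group and contains a distinguished basis of $x^2+y^3+z^7$. Then this set consists of all roots that have intersection number $1$ with some vector. Dehn twists take Lagrangian spheres to Lagrangian spheres and realise the reflections, so the first half of (3) follows.

For the second half, replace the last arc by an embedded arc that leaves $\Delta$ and runs once around $v$. The sphere over it is still Lagrangian and misses $T\cup T'$, because $c_1$ is disjoint from $\Sigma'$. The union of $\Delta_1$, $\Delta_2$ and this arc is contractible, and the same argument applies.
\end{proof}

Put $R=\Z[v^{\pm1}]$. Suppose that $L_V$ contains $(r-1)H$, where $r\ge3$. Let $e_i,f_i$ be a standard basis of $(r-1)H\oplus H'$, with $e_r,f_r\in H'$. These classes span a free submodule $R^{2r}=E\oplus F$ of $\pi_2(Q^0)$, where $E$ is spanned by the $e_i$ and $F$ by the $f_i$. The equivariant intersection form $\langle\,\cdot\,,\cdot\,\rangle$ is hyperbolic on it.

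\begin{lem}\label{matrices}
Let $G$ be a product of elementary $r\times r$ matrices over $R$, and let $B,C$ be skew-symmetric integer matrices. Then the automorphism
\begin{equation}\label{psi}
\psi=\begin{pmatrix}G&0\\0&(G^*)^{-1}\end{pmatrix}
\begin{pmatrix}1&0\\-C&1\end{pmatrix}
\begin{pmatrix}1&-B\\0&1\end{pmatrix}
\end{equation}
of $E\oplus F$ is induced by a product of Dehn twists along Lagrangian spheres in $Q^0$ whose classes lie in $E\oplus F$.
\end{lem}

\begin{proof}
The Dehn twist along a sphere in the class $w$ acts by $\rho_w(z)=z+\langle z,w\rangle w$. Let $x$ and $y$ be basis vectors from different planes, and let $w$ be a root in a third plane. A direct computation gives
\[\rho_{w+x}\,\rho_w\,\rho_{w+y}\,\rho_{w+x+y}(z)=z+\langle z,y\rangle x-\langle z,x\rangle y.\]
Applied in $(r-1)H\oplus H'$, this realises the last two factors of \eqref{psi}. It also realises the first factor when $G$ is an elementary matrix $E_{ij}(1)$. Applied in $(r-1)H\oplus vH'$, it realises $G=E_{rj}(v)$ and $G=E_{jr}(v^{-1})$. These matrices generate all elementary matrices over $R$, by conjugation with $SL_r(\Z)$ and the relation $[E_{ij}(a),E_{jk}(b)]=E_{ik}(ab)$.
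\end{proof}

\section{Proof of Theorem \ref{main}}

We first describe $M$ by surgery. A \emph{slab} in $S^1\times Z$ is a subset $I\times Z$, where $I\subset S^1$ is an interval.

\begin{lem}\label{surgery}
Let $M$ be as in Theorem \ref{main}, with $k_0=\kappa+8$ for some $\kappa\ge0$, and suppose that $W_3(M)=0$. Then there is a closed simply connected smooth 4-manifold $Z$ of signature $\sigma(M)$ with
\[H_2(Z)=\Lambda\oplus\kappa H\oplus L_1\]
that has the following properties. The lattice $L_1$ is even and indefinite. We have $\Lambda=0$ if $M$ is spin, and otherwise $\Lambda$ is positive definite and diagonal of rank between $1$ and $8$. Finally,
\[M\cong(S^1\times Z)(\cH+\Theta),\]
where $\cH$ is a link in a slab whose components represent roots $x_1,\dots,x_p\in L_1$, and $\Theta$ is a skew-hermitian matrix over $\Z[t^{\pm1}]$.
\end{lem}

\begin{proof}
We first find $\Lambda\oplus\kappa H$ inside $H^2(M)$. In the spin case there is nothing to do. Otherwise let $c$ be an integral lift of $w_2(M)$. By restriction to a hypersurface, $c$ is characteristic for $\lambda_M$ and $\lambda_M(c,c)\equiv\sigma(M)$ mod $8$.

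A vector of odd square together with an orthogonal hyperbolic plane spans a lattice that contains a vector of square $1$ with odd orthogonal complement. So by using up $m\le7$ planes we find orthonormal vectors $u_1,\dots,u_m$ with $m+1\equiv\sigma(M)$ mod $8$. The projection $c'$ of $c$ to their orthogonal complement has square $1$ mod $8$, and its components in the remaining planes are divisible by $2$. We remove these components and then add twice a vector from one of the planes, so that $c'$ has square $1$. Then $\Lambda=\langle c',u_1,\dots,u_m\rangle$ contains a primitive lift of $w_2(M)$ and is orthogonal to $\kappa$ of the planes.

Choose an even unimodular lattice $L_1\supset2H$ of signature $\sigma(M)-\operatorname{rank}\Lambda$, with rank so large that a manifold $Z$ as in the statement exists. In the spin case this is possible by Rochlin's theorem. The class $\phi$ and a basis of $\Lambda\oplus\kappa H$, of rank $d$ say, define maps from $M$ and from $S^1\times Z$ to $S^1\times K$, where $K=K(\Z^d,2)$. In the odd case we take the first basis vector to be the lift of $w_2$, regard it as the class of a spin$^c$ structure, and replace $K$ by $K(\Z^{d-1},2)$.

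The Atiyah-Hirzebruch spectral sequence shows that the spin, respectively spin$^c$, bordism group of $K$ vanishes in degree $5$, and that in degree $4$ it is detected by the signature and the cup products of the $d$ classes. In the spin$^c$ case this holds because the coefficients are $\Z,0,\Z,0,\Z^2,0$. In the spin case it holds because $Sq^2$ is exact on $H^*(K,\Z_2)$ in degrees $2$ and $4$. Hence $S^1\times Z$ and $M$ are bordant over $S^1\times K$. By surgery below the middle dimension we may assume that the bordism $W$ has $\pi_1(W)=\Z$ and that the $d$ classes identify $\pi_2(W)$ with $\Z^d$ (cf.\ \cite{Kr1}).

Since $\Lambda\oplus\kappa H$ is unimodular, the second homotopy groups of both ends map onto $\pi_2(W)$. For $S^1\times Z$ the kernel is $L_1$. Thus $W$ is 2-connected relative to either end, and by handle trading it can be built on $S^1\times Z$ with handles of index $3$ and $4$ only. The boundary map of the handle complex is split injective by duality. Stably free $\Z[t^{\pm1}]$-modules are free and the Whitehead group vanishes, so the 4-handles can be cancelled as in the $s$-cobordism theorem.

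Hence $M$ is obtained from $S^1\times Z$ by surgery on a link whose classes generate $L_1$. We can add Hopf links, and $GL_p(\Z)$ is transitive on the generating $p$-tuples of $L_1$. Since $L_1\supset2H$ is generated by roots, handle slides turn all the classes into roots. The link is then homotopic to a link $\cH$ in a slab, and so it has the form $\cH+\Theta$.
\end{proof}

We turn to the symplectic construction. Let $Q$ be as in Lemma \ref{Q}. Let $P$ be a closed symplectic 4-manifold containing a symplectic torus $T_P$ with trivial normal bundle and simply connected exterior $P^0$. The sum $Z'=P^0\cup Q^0$ is simply connected, and we choose the framings so that it is spin if $P$ is. Put
\[Y_0=S^1\times Q^0,\qquad \pi_1(Y_0)=\langle t,v\rangle,\]
and call the first coordinate of $Y_0$ the \emph{height}.

Suppose that a link in $Y_0$ consists of Lagrangian spheres in $Q^0$ placed at distinct heights. Then surgery on it gives the mapping torus of the product of the corresponding Dehn twists, since both operations describe the effect of Lefschetz critical points on the boundary of a fibration. We call such a link \emph{Lagrangian}.

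\begin{lem}\label{sum}
There is an embedding $j\colon S^1\times Y_0\to S^1\times(S^1\times Z')$ that is the identity on $T^2\times V$, satisfies $j_*(v)=t$, and has the following property. For every Lagrangian link $\cL$, replacing the image of $j$ by $S^1\times Y_0(\cL)$ gives a symplectic manifold.
\end{lem}

\begin{proof}
Scale the symplectic forms so that $T_P$ and $T$ have area one. Choose coordinates $(a,b)$ and $(a',b')$ in $(\mathbb R/\Z)^2$ on these tori in which the area forms are standard, such that the $a'$-circle is null-homotopic in $Q$ and the $b'$-circle represents $v$.

The manifold $T^2\times P$ has the symplectic form $d\theta\wedge dt+\omega_P$. If $\Psi$ is the product of Dehn twists given by $\cL$, then the product of $S^1$ with the mapping torus of $\Psi\colon Q\to Q$ has the symplectic form $d\theta\wedge d\tau+\omega_Q$, where $\tau$ is the height. These manifolds contain the symplectic 4-tori $T^2\times T_P$ and $T^2\times T$, with trivial normal bundles. The map
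\[(\theta,t,a,b)\longmapsto(\theta,\tau,a',b')=(\theta,\ t-b,\ a+\theta,\ b)\]
pulls $d\theta\wedge d\tau+da'\wedge db'$ back to $d\theta\wedge dt+da\wedge db$. So we can use it to form a symplectic sum $X(\cL)$ \cite{Go}. This is obtained from $X(\emptyset)$ by replacing $S^1\times Y_0$ by $S^1\times Y_0(\cL)$, and it remains to identify $X(\emptyset)$.

Choose $h\colon Q^0\to\mathbb R/\Z$ that equals $b'$ on the boundary and is zero on $V$, and use the coordinate $t=\tau+h$ on $T^2\times Q^0$. This exhibits $X(\emptyset)$ as the product of the $t$-circle with the mapping torus of a diffeomorphism $f$ of $Z'$. Here $f$ is supported in a collar of the 3-torus $\partial Q^0$, where it rotates once in the $a$-direction. The loop $v$ has degree one in $t$ and degree zero in $\theta$.

The manifold $Z''=Z'\setminus\operatorname{int}V$ is simply connected and has connected boundary. Let $x$ be a relative 2-cycle in $Z''$. Then $f(x)-x$ is homologous, up to sign, to the torus swept out by rotating $x\cap\partial Q^0$ in the $a$-direction. As $h$ vanishes on $V$, it has degree zero on $x\cap\partial Q^0$. So this curve is homologous in $\partial Q^0$ to a combination of the $a$-circle and the meridian. The first sweeps out zero. The second sweeps out the boundary of a regular level set of $h$, which lies in $Z''$. Hence $f(x)-x$ is null-homologous in $Z''$ for all $x$.

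By \cite{OP}, a diffeomorphism of a compact simply connected 4-manifold with connected boundary that fixes the boundary and has this property is smoothly pseudo-isotopic to the identity relative to the boundary. Thus $X(\emptyset)\cong T^2\times Z'$, by a diffeomorphism that is the identity on $T^2\times V$.
\end{proof}

Now suppose that $L_V$ contains a unimodular lattice $L_1\oplus(r-1)H$. Let $x_1,\dots,x_p\in L_1$ be roots and let $i_1,\dots,i_p\le r$ be distinct indices. We consider three links in $Y_0$.
\begin{itemize}
\item The link $\cK\subset S^1\times V$ consists of spheres representing the $e_i$ at heights near $\frac14$ and the $f_i$ at heights near $\frac34$, each in its own thin slab.
\item The Lagrangian link $\cS\subset S^1\times V$ consists of spheres in the classes $x_k+e_{i_k}$, at heights near $\frac12$. It exists by Lemma \ref{Q}.
\item The Lagrangian link $\cT$ lies at heights near $0$ and realises a matrix $\psi$ as in Lemma \ref{matrices}.
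\end{itemize}
Put $Y=Y_0(\cK)$, and let $\Pi$ be the $r\times p$ matrix with entries $1$ in the positions $(i_k,k)$ and $0$ elsewhere.

\begin{lem}\label{linking}
Relative to the boundary, $Y_0(\cT\cup\cS)$ is diffeomorphic to $Y((\cS\sqcup\cO)+A)$, where $\cO$ has $2r$ components and
\[A=\begin{pmatrix}0&-\Pi^*&0\\ \Pi&B&t-G\\0&G^*-t^{-1}&C\end{pmatrix}.\]
\end{lem}

\begin{proof}
Let $Y'=Y_0(\cT\cup\cK)=Y(\cT)$, so that $Y_0(\cT\cup\cS)=Y'(\cS\cup\cK^*)$. We compute in the exterior of $\cK\cup\cS$ in the mapping torus $Y_0(\cT)$.

A class $x\in E\oplus F$ can be placed at any height outside the thin slabs. Moving it upwards past a component in the class $w$ adds $\langle x,w\rangle$ times the meridian; we orient meridians so that this sign is correct. The longitude of a component of $\cK$ equals its class placed just outside its slab. Indeed, the two differ by some integer multiple $n$ of the meridian. The resulting cycle in the boundary of the exterior in the slab bounds, so its square $\pm2n$ is zero.

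Let $\ell(x)$ denote $x$ placed just above $\cS$. Since $E$ is orthogonal to $E$ and to $L_1$, the longitudes of $\cK$ are $\ell(e_i)$ and $\ell(f_i)$. Define a linear map $m$ on $E\oplus F$ in terms of the meridians by
\[m(e_i)=m_{f_i},\qquad m(f_i)=m_{e_i}+\sum_k\Pi_{ik}\,m_{S_k}.\]
Let $p_E,p_F$ be the projections to $E$ and $F$. The class $x$ placed just above $\cT$ is $\ell(x)-m(p_Fx)$. Placed just below the next copy of $\cT$ it is $\ell(x)+m(p_Ex)$. The monodromy therefore gives
\[t\big(\ell(x)-m(p_Fx)\big)=\ell(\psi x)+m(p_E\psi x).\]
In other words $m\circ(tp_F+p_E\psi)=\ell\circ(t-\psi)$. Substituting \eqref{psi}, we find
\[tp_F+p_E\psi=\begin{pmatrix}G&-GB\\0&t\end{pmatrix},\qquad
m=\ell\circ\begin{pmatrix}tG^{-1}-1&B\\(G^*)^{-1}CG^{-1}&1-t^{-1}(G^*)^{-1}\end{pmatrix}.\]
This expresses the longitudes $m_{e_i},m_{f_i}$ of $\cK^*$ in terms of the meridians of $\cS\cup\cK^*$. In particular, $\cK^*$ is null-homotopic in $Y'$. The classes of $\cS$ in $Y'$ are the $x_k$, which are annihilated by $t-1$, so they have zero equivariant intersection with all 3-cycles. By (L2) the link $\cS\cup\cK^*$ is obtained from $\cS\sqcup\cO$ by adding the matrix
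\[\begin{pmatrix}0&-\Pi^*&0\\ \Pi&B&tG^{-1}-1\\0&1-t^{-1}(G^*)^{-1}&(G^*)^{-1}CG^{-1}\end{pmatrix}.\]
Handle slides with matrix $\operatorname{diag}(1,1,G)$ turn this into $A$.

It remains to show that $Y'\cong Y$ relative to the boundary and to a neighbourhood of $\cS$. We work in the exterior of $\cS$. In $Y$, the classes $e_i$ at height $0$ bound in the surgered slabs above them, and the classes $f_i$ bound in the surgered slabs below them. So $\cT$ is null-homotopic and has the form $\cO+A'$. In the universal cover the bounding chains lie at heights between $-\frac13$ and $\frac13$. They therefore miss the translates of $\cT$ by non-zero powers of $t$, and $A'$ has entries in $R$.

In $Y'$ the same argument kills $E$ and $\psi^{-1}F$. These span $E\oplus F$, because the upper left block $G$ of $\psi$ is invertible. Each component of $\cT^*$ lies in the product of an interval with a neighbourhood of a Lagrangian sphere of $\cT$, so its class lies in $E\oplus F$. Hence $\cT^*$ is null-homotopic as well. By (L2) the meridians of $\cT$ are then linear combinations of its longitudes, which means that $A'$ is invertible. Now (L3) applies.
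\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications $(1)\Longrightarrow(2)\Longrightarrow(3)$ are clear.

$(3)\Longrightarrow(1)$: We first fix the constant. The manifold $P$ will be an elliptic surface $E(2n)$ if $M$ is spin, and a blow-up of a $K3$ surface otherwise, with $-17-\kappa_0\le\sigma(P)\le-17$. In both cases $T_P$ is an elliptic fiber. There are finitely many such manifolds. So by Lemma \ref{Q} there is a constant $\kappa$ such that the quotient of $H_2(Z')$ by the image of $L_V$ is always generated by $\kappa$ elements. We put $k_0=\kappa+8$.

Let $Z,\Lambda,L_1,\cH,\Theta$ and $x_1,\dots,x_p$ be given by Lemma \ref{surgery}. Choose $D\ge3$ greater than the absolute value of every exponent of $t$ in $\Theta$. Choose $Q$ and $P$ such that $\sigma(Z')=\sigma(M)$ and $b_2(Z')$ is very large. Then $Z'$ has the same parity as $Z$, and we can write $H_2(Z')=H'\oplus\Lambda\oplus L'$ with $L'$ even.

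The projection of $H_2(Z')$ to its quotient by the image of $L_V$ factors through $\Z^\kappa$. Hence there are $\kappa$ vectors in $L'$ whose orthogonal complement in $L'$ lies in the image of $L_V$. In an even unimodular lattice containing $2H$, every primitive vector lies in a hyperbolic plane \cite{W1}. By induction the $\kappa$ vectors lie in a summand $\kappa H$ of $L'$. Its complement lifts to a unimodular sublattice of $L_V$. By the classification of indefinite forms this sublattice is $L_1\oplus(r-1)H$, and we may assume that $r\ge2pD$. Thus
\begin{equation}\label{isometry}
H_2(Z')\cong H_2(Z)\oplus rH,
\end{equation}
and we are in the situation of Lemma \ref{linking}. Write $r=D_1+\dots+D_{2p}$ with all $D_i\ge D$. We label the $r$ planes by pairs $(i,a)$ with $1\le i\le2p$ and $0\le a<D_i$, and we take $i_k=(k,0)$.

Let $N=(S^1\times Z')(\cK)$. We claim that, after changing $\Theta$ by an integer matrix,
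\begin{equation}\label{M}
M\cong N(\cS+\Theta).
\end{equation}
The isometry \eqref{isometry} is induced by an $h$-cobordism $W$ from $Z'$ to $Z\#r(S^2\times S^2)$ (\cite{W2}, \cite{Kr2}). The components of $\cK\cup\cS$ lie in disjoint slabs, and each slab of $S^1\times W$ is a simply connected 6-manifold. By the Whitney trick the link therefore extends to a concordance, with one cylinder in each slab. We can choose it so that $\cK$ ends at the standard spheres of the summands $S^2\times S^2$. The exterior of the concordance is an $h$-cobordism with fundamental group $\Z$, and hence a product. So we may replace $Z'$ by $Z\#r(S^2\times S^2)$ and assume that $\cK$ is standard.

Surgery on the $e_i$ inserts the trace of the 4-dimensional surgery on these spheres, followed by its reverse, and the same holds for the $f_i$. The reversed trace for the $e_i$ cancels the trace for the $f_i$, and vice versa. So $N$ is the mapping torus of a diffeomorphism of $Z$ supported in a ball. This is $S^1\times Z$, since every diffeomorphism of $S^4$ extends over the 5-ball. The link $\cS$ lies in a slab and represents $x_1,\dots,x_p$. It thus differs from $\cH$ by an integer matrix, which proves \eqref{M}.

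We now choose $\psi$. Let $G$ be the direct sum of the companion matrices $G_i$ of the monic polynomials
\[q_i(t)=(t-v)^2\big(t^{D_i-2}+(-1)^{D_i}v^{-2}\big)\in R[t].\]
Our convention is that $G_i$ sends each basis vector except the last to the next one. Each $G_i$ is the product of a signed permutation matrix of determinant one and a unipotent triangular matrix, so $G$ is a product of elementary matrices. Consider the $2p\times2p$ matrices
\[A_0=\begin{pmatrix}0&1\\-1&\Theta\end{pmatrix}=\sum_{|a|<D}A^{(a)}t^a,\qquad C_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
For $0\le a<D$ put $B_{(i,a),(k,0)}=A^{(a)}_{ik}$ and $B_{(i,0),(k,a)}=A^{(-a)}_{ik}$, and let all other entries of $B$ be zero. Let $C$ be equal to $C_0$ on the indices $(i,D_i-1)$ and zero elsewhere. Then $B$ and $C$ are skew-symmetric integer matrices.

Regard the matrix $A$ of Lemma \ref{linking} as a form $(x,y)\mapsto x^*Ay$. Denote the basis vectors of its three blocks by $S_k$, $\epsilon_{i,a}$ and $\eta_{i,a}$, and replace $\epsilon_{i,0}$ by $\xi_i=\sum_at^{-a}\epsilon_{i,a}$. The vectors $\eta_{i,a}$ with $a<D_i-1$ span an isotropic summand. It is orthogonal to all $S_k$, $\xi_k$ and $\eta_{k,D_k-1}$, and it pairs with the $\epsilon_{i,a}$, $a\ge1$, by an invertible triangular matrix. By adding elements of this summand to the other basis vectors we split off $r-2p$ copies of $J$.

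On the remaining vectors $S_k$, $\xi_i$, $\eta_{i,D_i-1}$ the form is
\[\begin{pmatrix}0&-\Pi_0^*&0\\ \Pi_0&A_0&\operatorname{diag}(q_i)\\0&-\operatorname{diag}(\bar q_i)&C_0\end{pmatrix},\qquad \Pi_0=\begin{pmatrix}1\\0\end{pmatrix}.\]
Put $s=tv^{-1}$, so that all $q_i$ and $\bar q_i$ are divisible by $(s-1)^2$. Replace $S_k$ by
\[S_k-\xi_{p+k}-\sum_{i\le p}\Theta_{ik}\,\xi_i .\]
These vectors are orthogonal to all $\xi_i$, and the form on them is $\Theta$. Both $A_0$ and $C_0$ can be turned into sums of copies of $J$ by elementary operations. All our changes of basis only involve slides over components of $\cO$, together with reordering and reorienting these components. By (L1) and Lemma \ref{linking} we conclude that
\[Y_0(\cT\cup\cS)\cong Y(\cL+A''),\qquad \cL=(\cS+\Theta)\sqcup(\cO+J\oplus\dots\oplus J),\]
relative to the boundary, where the entries of $A''$ are divisible by $(s-1)^2$.

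The embedding $j$ of Lemma \ref{sum} is the identity on $T^2\times V$. So it induces an embedding $S^1\times Y\to S^1\times N$ that is the identity on $S^1\times U$, where $U=(S^1\times V)(\cK)$. This embedding kills $s$, and $\cL$ can be taken to lie in $U$. Since $\cT\cup\cS$ is a Lagrangian link, replacing $S^1\times Y$ by $S^1\times Y(\cL+A'')$ gives a symplectic manifold by Lemma \ref{sum}. By Lemma \ref{invisible}, (L3) and \eqref{M}, this manifold is
\[S^1\times N(\cL)\cong S^1\times N(\cS+\Theta)\cong S^1\times M.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
For $M=S^1\times Z$ we have $W_3(M)=0$, and $\lambda_M$ is the intersection form of $Z$. This form contains $k_0H$, and it is odd unless $M$ is spin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{noaction}]
The manifold $X=S^1\times M$ is symplectic by Theorem \ref{main}. Suppose that a non-trivial circle action with generating vector field $\zeta$ preserves a symplectic form $\omega$, and let $z\in\pi_1(X)=\Z^2$ be the class of an orbit. Since $X$ is spin, its higher $\hat A$-genus
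\[\langle\hat A(X)\cup d\theta\cup\phi,[X]\rangle=\pm\sigma(M)/8\]
would vanish if $z$ were trivial \cite{BrH}. So $z$ is non-trivial and the action has no fixed points.

Both $z$ and the class of the first factor act trivially on $\pi_2(X)$, which is a finitely generated $\Z[t^{\pm1}]$-module but not a finitely generated group. Hence $\phi(z)=0$. The closed form $\iota_\zeta\omega$ has no zeros and vanishes on the orbits, so its class is a non-zero multiple of $\phi$. Thus $\phi$ is represented by a fibration of $X$ over $S^1$. Then $\pi_2(X)$ is finitely generated over the fundamental group of the fiber. This group acts trivially, which is a contradiction.
\end{proof}

\begin{rem}
Some hypothesis on $\lambda_M$ is necessary in Theorem \ref{main}, since $S^1\times M$ has a degree two class of non-zero cube only if $\lambda_M\neq0$. We have not tried to make $k_0$ small, and the proof does not reach definite forms: the torus $T$ survives as a non-zero class of square zero. In particular, we do not decide whether $T^2\times(\mathbb{CP}^2\#\mathbb{CP}^2)$ is symplectic. Non-spin manifolds with $\lambda_M$ even are covered only after a sum with $S^1\times\mathbb{CP}^2$. Finally, our surgeries never change the fundamental group. It would be interesting to know whether, for general $\pi_1(M)$, a symplectic form on $S^1\times M$ forces the existence of a homomorphism from $\pi_1(M)$ onto $\Z$ with finitely generated kernel.
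\end{rem}

\begin{thebibliography}{99}

\bibitem{Akh} A. Akhmedov, \emph{Symplectic Calabi-Yau 6-manifolds}, Adv. Math. 262 (2014).

\bibitem{Bal} S. Baldridge, \emph{Seiberg-Witten vanishing theorem for $S^1$-manifolds with fixed points}, Pacific J. Math. 217 (2004), 1--10.

\bibitem{BH} R. \.I. Baykur and N. Hamada, \emph{Lefschetz fibrations with arbitrary signature}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Bea} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Lecture Notes in Math. 1194, Springer, 1986.

\bibitem{Bow} J. Bowden, \emph{Symplectic 4-manifolds with fixed point free circle actions}, arXiv:1206.0458.

\bibitem{BCS} J. Bowden, D. Crowley and A. Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. London Math. Soc. 109 (2014).

\bibitem{BrH} W. Browder and W.-C. Hsiang, \emph{$G$-actions and the fundamental group}, Invent. Math. 65 (1982), 411--424.

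\bibitem{Chen} W. Chen, \emph{Seiberg-Witten invariants of 3-orbifolds and non-K\"ahler surfaces}, J. G\"okova Geom. Topol. 6 (2012).

\bibitem{Eb} W. Ebeling, \emph{The monodromy groups of isolated singularities of complete intersections}, Lecture Notes in Math. 1293, Springer, 1987.

\bibitem{EN} H. Endo and S. Nagami, \emph{Signature of relations in mapping class groups and non-holomorphic Lefschetz fibrations}, Trans. Amer. Math. Soc. 357 (2005), 3179--3199.

\bibitem{FV1} S. Friedl and S. Vidussi, \emph{Twisted Alexander polynomials detect fibered 3-manifolds}, Ann. of Math. 173 (2011), 1587--1643.

\bibitem{FV2} S. Friedl and S. Vidussi, \emph{A vanishing theorem for twisted Alexander polynomials with applications to symplectic 4-manifolds}, J. Eur. Math. Soc. 15 (2013), 2027--2041.

\bibitem{Gh} P. Ghosh, \emph{Gauge theory and symplectic structures}, arXiv:2609.02699.

\bibitem{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

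\bibitem{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{HPT} B. Hajduk, K. Pawa{\l}owski and A. Tralle, \emph{Non-symplectic smooth circle actions on symplectic manifolds}, arXiv:1001.0680.

\bibitem{Hud} J. F. P. Hudson, \emph{Concordance, isotopy, and diffeotopy}, Ann. of Math. 91 (1970), 425--448.

\bibitem{Kr1} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999), 707--754.

\bibitem{Kr2} M. Kreck, \emph{$h$-cobordisms between 1-connected 4-manifolds}, Geom. Topol. 5 (2001), 1--6.

\bibitem{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, arXiv:2207.05986.

\bibitem{Sh} J. Shaneson, \emph{Wall's surgery obstruction groups for $G\times\Z$}, Ann. of Math. 90 (1969), 296--334.

\bibitem{St} A. Stipsicz, \emph{Spin structures on Lefschetz fibrations}, Bull. London Math. Soc. 33 (2001), 466--472.

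\bibitem{W1} C. T. C. Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. 147 (1962), 328--338.

\bibitem{W2} C. T. C. Wall, \emph{On simply-connected 4-manifolds}, J. London Math. Soc. 39 (1964), 141--149.

\bibitem{W3} C. T. C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\end{thebibliography}
\end{document}
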